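\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,total={6.5in,10in}]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\ex}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\lip}{\mathrm{lip}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tan}{Tan}

\begin{document}

\title[Riesz Transform Bounds and Parabolic Uniform Rectifiability]{Riesz Transform Bounds and Parabolic Uniform Rectifiability of Ahlfors Regular Measures}
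\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Hoffman and Jaye: if an Ahlfors--David regular measure of codimension one in parabolic space satisfies the higher spatial dimension condition and has an $L^2$ bounded parabolic Riesz transform, then it is parabolic uniformly rectifiable. The statement remains true in codimension two. It is false in every larger codimension, where one more packing condition is necessary and sufficient. For parabolic Lipschitz graphs, with any Lipschitz constant and in any codimension, bounds for the transversal Riesz transforms imply regularity. We also show that, without the higher spatial dimension condition, the Riesz transform can be bounded while another spatially odd singular integral is not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

David and Semmes \cite{DS1} proved that an Ahlfors--David regular (ADR) measure of integer dimension in $\R^n$ is uniformly rectifiable precisely when all smooth odd Calder\'on--Zygmund kernels define bounded operators on its $L^2$ space. They asked in \cite{DS2} whether the Riesz kernel alone is enough. It is enough in dimension one, by Mattila, Melnikov and Verdera \cite{MMV}, and in codimension one, by Nazarov, Tolsa and Volberg \cite{NTV}. A proof for the other dimensions appears in the recent preprint \cite{OAI}. This paper treats the corresponding question for the heat equation.

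Parabolic space is $\PP^n=\R^n\times\R$ with the distance given by $\|(X,t)\|=|X|+|t|^{1/2}$, and $B(p,r)$ is the open ball for this distance. Fix $0\le k\le n-1$ and put $d=k+2$. A measure $\mu$ with support $E$ is \emph{$d$-ADR} if $\diam E>0$ and
\[
C_0^{-1}r^d\le\mu(B(p,r))\le C_0r^d,\qquad p\in E,\quad 0<r\le\diam E.
\]
Its \emph{codimension} is $n-k$. A \emph{vertical plane} is a set $V\times\R$, where $V\subset\R^n$ is an affine $k$-plane. Let
\[
\beta(p,r)^2=\inf_L\,r^{-d-2}\int_{B(p,r)}\dist(q,L)^2\,d\mu(q),
\]
with $L$ ranging over vertical planes. Then $\mu$ is \emph{parabolic uniformly rectifiable} if
\[
\int_0^R\int_{B(p,R)}\beta(q,r)^2\,d\mu(q)\,\frac{dr}r\lesssim R^d,\qquad p\in E,\quad 0<R<\diam E .
\]
A kernel $H\in C^\infty(\PP^n\setminus\{0\})$ is \emph{admissible} if $H(-X,t)=-H(X,t)$ and $|\nabla^a\partial_t^bH(p)|\lesssim_{a,b}\|p\|^{-d-a-2b}$ for all $a,b\geq0$. Its operator is \emph{bounded on $L^2(\mu)$} if the truncations to $\|p-q\|>\eps$ are bounded uniformly in $\eps$. The \emph{parabolic Riesz transform} $\mathcal R^+$ has the admissible kernel
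\[
K^+(X,t)=\frac{X}{t^{(k+3)/2}}\exp\Big(-\frac{|X|^2}{4t}\Big)\mathbf 1_{\{t>0\}} .
\]
In codimension one this is, up to a constant, the gradient in $X$ of the heat kernel.

Parabolic uniform rectifiability is due to Hofmann, Lewis and Nystr\"om; see \cite{HLN}. In codimension one it implies that admissible operators are bounded \cite{BHHLN1,BHHLN2}. Hoffman and Jaye \cite{HJ} found that the converse fails, because admissible kernels cancel on \emph{product measures}. By this we mean $d$-ADR measures, with constant $C_0$, of the form $\mathcal H^m|_V\otimes\vartheta$, where $V$ is an affine plane of dimension $m\in\{k+1,k+2\}$ and $\vartheta$ is a measure on the time axis. They proved that a measure which is rarely close to a product, and for which \emph{all} admissible operators are bounded, is parabolic uniformly rectifiable.

To make ``rarely'' precise, let $\DD$ be a dyadic grid on $E$ \cite{Chr,DS1}. Each cube $Q$ has a side length $\ell(Q)\in2^{\mathbb Z}$ and a center $c_Q\in Q$, with $\diam Q<\ell(Q)\le\diam E$ and $\mu(Q)\approx\ell(Q)^d$. Write $\lambda B_Q=B(c_Q,\lambda\ell(Q))$. A function $a:\DD\to[0,\infty)$ is \emph{Carleson} if $\sum_{Q\subseteq S}a(Q)\mu(Q)\lesssim\mu(S)$ for all $S\in\DD$. A family of cubes is Carleson if its indicator function is.

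\begin{definition}
For $0<\eta<1$, let $\mathcal P_\eta$ consist of the cubes $Q$ for which some product measure $\sigma$ satisfies $|\int f\,d(\mu-\sigma)|\le\eta\,\ell(Q)^{d+1}$ for all $1$-Lipschitz $f$ supported in $\eta^{-1}B_Q$. Let $\mathcal S_\eta$ consist of the cubes $Q$ such that $|t-s|\le\eta\,\ell(Q)^2$ for all $(X,t),(Y,s)\in E\cap2B_Q$. We say that $\mu$ satisfies the \emph{higher spatial dimension condition} (HSDC) if $\mathcal P_\eta$ is Carleson for some $\eta$. It satisfies the \emph{time slice condition} (TSC) if $\mathcal S_\eta$ is Carleson for some $\eta$.
\end{definition}

The HSDC was introduced in \cite{HJ}. We test on the large ball $\eta^{-1}B_Q$ so that the $\eps$-HSDC of that paper, for any $\eps>0$, implies the condition above. The choice of parabolic norm plays no role in what follows.

\begin{conjecture*}[{\cite[Conjecture 1.3]{HJ}}]
In codimension one, the HSDC and the $L^2(\mu)$ boundedness of $\mathcal R^+$ together imply that $\mu$ is parabolic uniformly rectifiable.
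\end{conjecture*}

Two partial results are known. Hoffman \cite{Hof} proved the conclusion when $E$ is a Lip$(1,1/2)$ graph with small constant. Building on this, Hoffman, Hyde and Mourgoglou \cite{HHM} proved it for $k\ge1$ when $E$ satisfies the bilateral weak geometric lemma, or equivalently is bilaterally approximated by unions of vertical planes. That hypothesis is strictly stronger than the HSDC, and a Lip$(1,1/2)$ graph need not satisfy it. The analogue of the conjecture in Heisenberg groups is the subject of a recent preprint of Cao \cite{Cao}.

We prove the conjecture and determine what happens in every codimension.

\begin{theorem}\label{main}
Let $0\le k\le n-1$ and let $\mu$ be a $(k+2)$-ADR measure on $\PP^n$.
\begin{enumerate}[\rm(a)]
\item $\mu$ is parabolic uniformly rectifiable if and only if $\mathcal R^+$ is bounded on $L^2(\mu)$ and $\mu$ satisfies the HSDC and the TSC.
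\item If $n-k\le2$, the HSDC implies the TSC. In particular, the conjecture holds.
\item If $n-k\ge3$, the TSC cannot be omitted from {\rm(a)}.
\end{enumerate}
\end{theorem}

A Lip$(1,1/2)$ function is one that is Lipschitz for the parabolic distance. It is \emph{regular} if its half-order time derivative lies in parabolic BMO. The next result removes the smallness hypothesis from \cite[Theorem 1.1]{Hof}.

\begin{theorem}\label{graphs}
Let $0\le k\le n-1$, let $A:\PP^k\to\R^{n-k}$ be any Lip$(1,1/2)$ function, and let $\mu$ be a $(k+2)$-ADR measure with support $\{(x,A(x,t),t):(x,t)\in\PP^k\}$. If the last $n-k$ components of $\mathcal R^+$ are bounded on $L^2(\mu)$, then $\mu$ is parabolic uniformly rectifiable and $A$ is regular.
\end{theorem}

In codimension one we can also say what survives without the HSDC. Let $\mathcal L_\eta$ be the family of cubes near which $E$ is almost a union of horizontal layers. That is, $Q\in\mathcal L_\eta$ if $\dist((Y,t),E)\le\eta\,\ell(Q)$ whenever $(X,t)\in E\cap\eta^{-1}B_Q$ and $|Y-X|\le\eta^{-1}\ell(Q)$. Write $\beta(Q)=\beta(c_Q,2\ell(Q))$.

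\begin{theorem}\label{nohsdc}
Let $\mu$ be an $(n+1)$-ADR measure on $\PP^n$ such that $\mathcal R^+$ is bounded on $L^2(\mu)$. Then, for every $0<\eta<1$ and $S\in\DD$,
\[
\sum_{Q\subseteq S,\ Q\notin\mathcal L_\eta}\beta(Q)^2\mu(Q)\lesssim_\eta\mu(S).
\]
\end{theorem}

All admissible operators are bounded on the examples of \cite{HJ}. One might therefore hope that the Riesz transform controls all admissible operators with no geometric hypothesis. It does not, even in codimension one.

\begin{theorem}\label{counter}
For every $n\ge1$ there is an $(n+1)$-ADR measure $\mu$ on $\PP^n$ such that $\mathcal R^+$ is bounded on $L^2(\mu)$, while the operator of some admissible kernel is not.
\end{theorem}

The proof of Theorem \ref{main} has two parts. We find a flat cube near most cubes by passing to tangents of reflectionless measures. We then propagate flatness to smaller scales by dividing the height above a plane by its size and applying a Liouville theorem to the limit. This is the scheme of \cite{OAI}, which draws on the oscillation estimates of \cite{NTV} and the reflectionless measures of \cite{JN}; the normalization of heights is a form of the cylindrical blow-up of \cite{JNT}, also used in \cite{HJ}. Cao \cite{Cao} carries the scheme to Heisenberg groups. Like him, we use the HSDC to discard product tangents and we normalize test functions in an energy norm. Our estimate \eqref{density} is a variant of Tolsa's $\alpha$-number estimate \cite{To} and is close to \cite[Lemma 3.1]{Cao}. We prove all of these steps here.

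The heat kernel creates two difficulties. First, it vanishes when $t=0$. Hence it does not see subsets of a time slice, and its energy degenerates near them. This is the source of the TSC. Second, every measure $g(t)\,dx\,dt$ on a vertical plane is reflectionless. So the Riesz transform does not force the constant density that the Liouville theorem needs. We bound the number of scales with non-constant density by a separate argument, and start from cubes so flat that these scales do no harm.

Section \ref{sec:main} proves the positive results, except for the decay estimate, which is deferred to Section \ref{sec:decay}, and the singular integral bounds on uniformly rectifiable measures, which are in Appendix \ref{app}. Section \ref{sec:examples} proves Theorem \ref{main}(c) and Theorem \ref{counter}.

\section{\texorpdfstring{$L^2$}{L2} Boundedness of the Riesz Transform Implies Parabolic Uniform Rectifiability}\label{sec:main}

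\subsection{Notation, Setting}

Implicit constants may depend on $n$, $k$, $C_0$, the constants in the hypotheses, and any parameter shown as a subscript. We write $B_r=B(0,r)$ and $\delta_r(X,t)=(rX,r^2t)$. We split $X=(x,z)\in\R^k\times\R^{n-k}$ and identify $\PP^k$ with $\{z=0\}$. The bound $\mu(B(p,r))\lesssim r^d$ holds for all balls. Cubes of different generations are regarded as distinct. For a vertical plane $L$, let $\pi_L$ be the orthogonal projection onto $L$. Let $\angle(L,L')$ be the operator norm of the difference of the linear parts of $\pi_L$ and $\pi_{L'}$.

Write $P\sim_NQ$ if $c_P\in NB_Q$ and $N^{-1}\le\ell(P)/\ell(Q)\le N$. Write $P\prec_NQ$ if $c_P\in NB_Q$ and $\ell(P)\le\ell(Q)$. Changing the order of summation shows that, if $a$ is Carleson, then so are
\begin{equation}\label{carl}
Q\mapsto\sum_{P\sim_NQ}a(P)\qquad\text{and}\qquad Q\mapsto\sum_{P\prec_NQ}\frac{\ell(P)\mu(P)}{\ell(Q)\mu(Q)}\,a(P).
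\end{equation}

For $p\in E$ and dyadic $r\le\diam E$, define the \emph{rescaling} $\mu_{p,r}(U)=r^{-d}\mu(p+\delta_rU)$, and put $\mu_Q=\mu_{c_Q,\ell(Q)}$. Any sequence of rescalings of measures with ADR constant $C_0$ has a weakly convergent subsequence. The limit has $0$ in its support, has upper $d$-growth, and satisfies the ADR inequalities for $r<1$. The supports converge locally in Hausdorff distance.

Fix a smooth $\zeta\ge0$, depending only on $|X|$ and $|t|$ and supported in $\{1/8<\|p\|<1\}$, with $\sum_{r\in2^{\mathbb Z}}\zeta\circ\delta_{1/r}=1$ away from $0$. For a kernel $H$, put $H_r=H\cdot(\zeta\circ\delta_{1/r})$. Sums over $r$ always run over dyadic numbers. We use the following known results.

\begin{enumerate}
\item[(K1)] (The $T1$ theorem \cite{DJS,Chr}.) An admissible kernel $H$ defines a bounded operator on $L^2(\mu)$ if both $H$ and $H(-\,\cdot)$ satisfy
\begin{equation}\label{T1}
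\int_{B(p,R)}\Big|\sum_{\eps<r\le R}H_r*\mu\Big|\,d\mu\lesssim R^d,\qquad p\in E,\quad0<\eps<R\le\diam E.
\end{equation}
Indeed, \eqref{T1} gives the BMO condition and the weak boundedness property, uniformly for the smooth truncations.
\item[(K2)] (\cite[Section 2]{HLN}, as formulated in \cite[Section 2.1]{Hof}.) A Lip$(1,1/2)$ function whose graph is parabolic uniformly rectifiable is regular, with control of the constants. For $k=0$, apply this to $(x,t)\mapsto A(t)$ on $\PP^1$.
\item[(K3)] (\cite[Theorem 1.5]{Hof}.) Every admissible operator is bounded on $L^2$ of the graph of a regular function, with a bound depending only on the kernel and the constants of the function. We need this only in Appendix \ref{app}.
\end{enumerate}

Since the Riesz transform is nonlocal, we measure flatness by a quantity that also sees larger balls. The \emph{excess} of $Q$ is $\ex(Q)=\min_L\ex(Q,L)$, where $L$ ranges over vertical planes and
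\[
\ex(Q,L)^2=\sup_{\lambda\ge1}\ \lambda^{-d-3}\ell(Q)^{-d-2}\int_{\lambda B_Q}\dist(q,L)^2\,d\mu(q).
\]
The minimum exists by lower semicontinuity. We fix a minimizer $L_Q$.

\begin{lemma}\label{excess}
\begin{enumerate}[\rm(a)]
\item $\beta(Q)\lesssim\ex(Q)\lesssim1$, and $\ex(P,L)\approx_N\ex(Q,L)$ if $P\sim_NQ$.
\item If $q\in E\cap\lambda B_Q$, then $\dist(q,L_Q)\lesssim_\lambda\ex(Q)^{2/(d+2)}\ell(Q)$.
\item If $P\sim_NQ$, then $\|\pi_{L_P}q-\pi_{L_Q}q\|\lesssim_N\ex(Q)(\ell(Q)+\|q-c_Q\|)$ for all $q\in\PP^n$. In particular, $\angle(L_P,L_Q)\lesssim_N\ex(Q)$.
\item $\mu$ is parabolic uniformly rectifiable if and only if $\ex^2$ is Carleson.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition. For (b), integrate over the ball about $q$ of radius $\min\{\dist(q,L_Q)/2,\ell(Q)\}$.

For (c), let $B=B(p,r)$ with $p\in E$ and $r\lesssim\diam E$. Suppose that the integrals of $\dist(\cdot,L)^2$ and $\dist(\cdot,L')^2$ over $B$ are at most $\delta^2r^{d+2}$. If $k\geq1$ and $V$ is a $(k-1)$-plane, the $\tau r$-neighborhood of $V\times\R$ in $B$ is covered by $O(\tau^{1-d})$ balls of radius $\tau r$, so it has measure $O(\tau r^d)$. By Chebyshev's inequality we can thus pick successively $k+1$ points of $B$, each within $O(\delta r)$ of both planes, whose spatial parts span a simplex of volume $\approx r^k$. By linear algebra,
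\[
\|\pi_Lq-\pi_{L'}q\|\lesssim\delta\,(r+\|q-p\|),\qquad q\in\PP^n .
\]
With (a), this gives (c). Applying the same inequality to the planes that minimize $\beta(P)$ for consecutive ancestors $P$ of $Q$, we get
\[
\ex(Q)\lesssim\sum_{P\supseteq Q}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{1/2}\beta(P)+\Big(\frac{\ell(Q)}{\diam E}\Big)^{1/2}.
\]
By Cauchy--Schwarz, $\ex^2$ is Carleson whenever $\beta^2$ is, and the converse follows from (a). The Carleson condition for $\beta^2$ is the dyadic form of parabolic uniform rectifiability.
\end{proof}

\subsection{Main Results}

As in \cite{Hof}, we symmetrize the kernel in time. Put
\[
\Phi(X,t)=|t|^{-(k+3)/2}\exp\Big(-\frac{|X|^2}{4|t|}\Big),\qquad K=X\Phi,\qquad K^\pm=K\mathbf 1_{\{\pm t>0\}},
\]
with $\Phi(X,0)=0$. The function $\Phi$ is even, smooth away from $0$, homogeneous of degree $-d-1$, and positive exactly where $t\ne0$. Since $K^+(-p)=-K^-(p)$, duality shows that a bound for a component of $K^+$ gives one for the same component of $K$. On $B(p,R)$, the sum below differs by $O(1)$ from the truncated operator applied to $\mathbf 1_{B(p,2R)}$. So the boundedness of $\mathcal R^+$ implies
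\begin{equation}\label{test}
\int_{B(p,R)}\Big|\sum_{\eps<r\le R}K_r*\mu\Big|^2d\mu\lesssim R^d,\qquad p\in E,\quad0<\eps<R .
\end{equation}
This is all that we use.

\begin{theorem}\label{main2}
Let $\mu$ be a $d$-ADR measure satisfying \eqref{test}.
\begin{enumerate}[\rm(a)]
\item If $\mu$ satisfies the HSDC and the TSC, then $\ex^2$ is Carleson.
\item If $k=n-1$, then $\ex^2\mathbf 1_{\DD\setminus\mathcal L_\eta}$ is Carleson for every $0<\eta<1$.
\end{enumerate}
\end{theorem}

\subsection{The Oscillation of the Riesz Transform}

For $U\subset\PP^n$ let
\[
[f]_U^2=\iint_{U\times U}\frac{|f(p)-f(q)|^2}{\|p-q\|^{d+1}}\,d\mu(p)\,d\mu(q),\qquad[f]=[f]_{\PP^n}.
\]
A $1$-Lipschitz function supported in a ball of radius $\rho$ has $[f]^2\lesssim\rho^{d+1}$. For $h\in L^1_{\rm loc}(\mu)$ and a compactly supported Lipschitz function $\varphi$, set
\begin{align*}
\Lambda_r(h,\varphi)&=\iint\varphi(p)\,(h(p)-h(q))\,\Phi_r(p-q)\,d\mu(p)\,d\mu(q)\\
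&=\frac12\iint(\varphi(p)-\varphi(q))(h(p)-h(q))\,\Phi_r(p-q)\,d\mu(p)\,d\mu(q),
\end{align*}
and $\Lambda=\Lambda^\mu=\sum_r\Lambda_r$. Note that $\Lambda_r(X,\varphi)=\int\varphi\,(K_r*\mu)\,d\mu$. Suppose $\supp\varphi\subset B_\rho$. Cauchy--Schwarz in the second formula gives
\begin{equation}\label{small}
|\Lambda_r(h,\varphi)|\lesssim r^{1/2}\rho^{d/2}\|\varphi\|_\lip[h]_{B_{2\rho}},\qquad r\le\rho .
\end{equation}
If $\int\varphi\,d\mu=0$, we may subtract $\Phi_r(-q)$ from $\Phi_r(p-q)$ in the term of the first formula that contains $h(q)$. This gives
\begin{equation}\label{large}
|\Lambda_r(h,\varphi)|\lesssim r^{-1}\|\varphi h\|_{L^1(\mu)}+\rho\,r^{-d-2}\|\varphi\|_{L^1(\mu)}\int_{B_{2r}}|h|\,d\mu,\qquad r\ge\rho .
\end{equation}
The right side is $O(r^{-1/2})$ as $r\to\infty$ if $\int_{B_r}|h|^2d\mu\lesssim r^{d+3}$ for $r\ge1$.

\begin{lemma}\label{conv}
Let $\mu_j\to\nu\ne0$ weakly, with uniform upper $d$-growth. Suppose that $h_j\mu_j\to h\nu$ weakly, that $\int_{B_r}|h_j|^2d\mu_j\lesssim r^{d+3}$ for $r\ge1$, and that $[h_j]_{B_\rho}$, computed with $\mu_j$, is bounded for each $\rho$. Let $\varphi,\chi$ be compactly supported Lipschitz functions with $\int\varphi\,d\nu=0$ and $\int\chi\,d\nu=1$. For large $j$, choose $c_j$ so that $\varphi_j=\varphi-c_j\chi$ has $\mu_j$-integral zero. Then $\Lambda^{\mu_j}(h_j,\varphi_j)\to\Lambda^\nu(h,\varphi)$. This applies in particular to $h_j=h=X$.
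\end{lemma}

\begin{proof}
We have $c_j\to0$ and $(h_j\mu_j)\otimes\mu_j\to(h\nu)\otimes\nu$. So each term $\Lambda_r$ converges. By \eqref{small} and \eqref{large}, the terms are $O(\min\{r,1/r\}^{1/2})$ uniformly in $j$.
\end{proof}

The next lemma is the Riesz system estimate of \cite[Section 14]{NTV}, with $[\,\cdot\,]$ in place of the Lipschitz norm. We will also apply it to Lebesgue measure on $\PP^k$.

\begin{lemma}\label{bessel}
Let $D_\alpha=B(p_\alpha,Nr_\alpha)$ be finitely many balls, with $p_\alpha\in E$ and dyadic $r_\alpha\le\diam E$. Suppose that the balls of any one radius have bounded overlap. Let $\varphi_\alpha$ be supported in $D_\alpha$, with $\int\varphi_\alpha\,d\mu=0$ and $\|\varphi_\alpha\|_2^2+r_\alpha[\varphi_\alpha]^2\le r_\alpha^d$. Then, in $L^2(\mu)$,
\[
\Big\|\sum_\alpha a_\alpha\varphi_\alpha\Big\|_2^2\lesssim_N\sum_\alpha a_\alpha^2r_\alpha^d,\qquad\sum_\alpha r_\alpha^{-d}|\langle g,\varphi_\alpha\rangle|^2\lesssim_N\|g\|_2^2 .
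\]
\end{lemma}

\begin{proof}
The two inequalities are dual. Put $f_r=\sum_{r_\alpha=r}a_\alpha\varphi_\alpha$ and $A_r^2=\sum_{r_\alpha=r}a_\alpha^2r^d$. Let $r_{\alpha'}=s\le r=r_\alpha$. Subtracting from $\varphi_\alpha$ its mean on $D_{\alpha'}$ gives $|\langle\varphi_\alpha,\varphi_{\alpha'}\rangle|\lesssim_Ns^{(d+1)/2}[\varphi_\alpha]_{D_{\alpha'}}$. Each $D_{\alpha'}$ meets boundedly many $D_\alpha$ with $r_\alpha=r$, and $\sum_{r_{\alpha'}=s}[\varphi_\alpha]^2_{D_{\alpha'}}\lesssim r^{d-1}$. Cauchy--Schwarz over the intersecting pairs gives $|\langle f_r,f_s\rangle|\lesssim_N(s/r)^{1/2}A_rA_s$. Now sum in $r$ and $s$.
\end{proof}

Define
\[
\omega_N(Q)=\ell(Q)^{-d}\sup_\varphi|\Lambda(X,\varphi)|,
\]
where $\varphi$ is Lipschitz, is supported in $NB_Q$, and satisfies $\int\varphi\,d\mu=0$ and $\|\varphi\|_2^2+\ell(Q)[\varphi]^2\le\ell(Q)^d$. This number is unchanged by rescaling.

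\begin{lemma}\label{osc}
If \eqref{test} holds, then $\omega_N^2$ is Carleson for every $N$.
\end{lemma}

\begin{proof}
Fix $S\in\DD$ and test functions $\varphi_Q$ for finitely many $Q\subseteq S$. Put $R=(N+1)\ell(S)$ and $g_\eps=\mathbf 1_{B(c_S,R)}\sum_{\eps<r\le R}K_r*\mu$. By \eqref{small} and \eqref{large}, with the origin moved to $c_Q$,
\[
\Lambda(X,\varphi_Q)=\lim_{\eps\to0}\langle g_\eps,\varphi_Q\rangle+O_N\big(\ell(Q)^{d+1}/\ell(S)\big).
\]
Lemma \ref{bessel} and \eqref{test} now give $\sum_Q\ell(Q)^{-d}|\Lambda(X,\varphi_Q)|^2\lesssim_N\mu(S)$.
\end{proof}

\subsection{Finding Flat Cubes}

In this subsection we prove the following proposition.

\begin{proposition}\label{seeds}
Given $\eps,\eta\in(0,1)$, there is $N$ such that the following holds whenever $\omega_N(Q)\le1/N$.
\begin{enumerate}[\rm(a)]
\item There is $P\sim_NQ$ with $\ex(P)\le\eps$ or $P\in\mathcal P_\eta\cup\mathcal S_\eta$.
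\item If $k=n-1$ and $Q\notin\mathcal L_\eta$, there is $P\sim_NQ$ with $\ex(P)\le\eps$.
\end{enumerate}
\end{proposition}

Let $\nu$ be a weak limit of rescalings. Call it \emph{reflectionless} if $\Lambda^\nu(X,\varphi)=0$ for all compactly supported Lipschitz $\varphi$ with $\int\varphi\,d\nu=0$. A \emph{tangent} of $\nu$ at $p\in\supp\nu$ is a weak limit of $\nu_{p,r_j}$ with dyadic $r_j\to0$. Let $\Tan(\nu)$ be the set of measures obtained from $\nu$ by passing to a tangent one or more times. Its members are weak limits of rescalings of $\nu$, and are ADR at all scales with constant $C_0$. By Lemma \ref{conv}, they are reflectionless if $\nu$ is.

\begin{lemma}\label{touch}
Let $\nu$ be reflectionless and supported in $V\times\R$, where $V$ is an affine plane of any dimension. Suppose that $\supp\nu$ is not of the form $V\times\Sigma$ with $\Sigma\subset\R$. Then some member of $\Tan(\nu)$ is supported either in $\{t=0\}$ or in $V'\times\R$, where $\dim V'=\dim V-1$.
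\end{lemma}

\begin{proof}
There are $X_0,X_1\in V$ and $t_0$ such that $(X_1,t_0)$ is in $\supp\nu$ and $(X_0,t_0)$ is not. Choose $\tau>0$ so that $\{X_0\}\times[t_0-\tau,t_0+\tau]$ misses $\supp\nu$. Choose $M$ with $M\tau^2>|X_1-X_0|^2$, and let $(X_*,t_*)$ minimize $|X-X_0|^2+M(t-t_0)^2$ on $\supp\nu$. Then $|t_*-t_0|<\tau$, so $v=X_*-X_0\ne0$. If $(X_*+rX,t_*+r^2t)\in\supp\nu$ with $(X,t)$ bounded, minimality gives $2r\,v\cdot X+O(r^2)\ge0$. Hence a tangent $\nu_1$ at $(X_*,t_*)$ is supported in $\{v\cdot X\ge0\}$.

For $a>0$ take $\phi_a\ge0$ supported in $B_a$, with $\int\phi_a\,d\nu_1=1$ and $\|\phi_a\|_\lip\lesssim a^{-d-1}$. The integral $\int\phi_a(K_r*\nu_1)\,d\nu_1$ is $O((r/a)^{1/2})$ for $r\le a$, by \eqref{small}. For $r>a$ it equals $K_r*\nu_1(0)+O(a/r)$. Thus, for $a<1$,
\[
0=v\cdot\Lambda^{\nu_1}(X,\phi_1-\phi_a)=\sum_{a<r\le1}\int(v\cdot X)\,\Phi_r\,d\nu_1+O(|v|).
\]
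The summands are nonnegative, so they tend to zero with $r$. By scaling, a tangent $\nu_2$ of $\nu_1$ at $0$ satisfies $\int(v\cdot X)\Phi_r\,d\nu_2=0$ for every $r$. Therefore
\[
\supp\nu_2\subset\{v\cdot X=0\}\cup\{t=0\}.
\]
If $\supp\nu_2\subset\{v\cdot X=0\}$, we are done, because $v$ is parallel to $V$. Otherwise, a tangent of $\nu_2$ at a point where $v\cdot X>0$ is supported in $\{t=0\}$.
\end{proof}

\begin{lemma}\label{three}
If $\nu$ is reflectionless, then some member of $\Tan(\nu)$ is supported in a vertical plane, or is supported in $\{t=0\}$, or is a product measure.
\end{lemma}

\begin{proof}
Suppose the first two alternatives fail. Choose $\nu'\in\Tan(\nu)$ and $V$ with $\supp\nu'\subset V\times\R$ and $m=\dim V$ as small as possible. Then $m>k$, and $\supp\nu'=V\times\Sigma$ by Lemma \ref{touch}. Put $\vartheta(I)=\nu'(\{|X|<1\}\times I)$. Covering and packing with balls of radius $r$ gives $\vartheta((t-r^2,t+r^2))\approx r^{d-m}$ for $t\in\Sigma$ and $r\le1$. Hence $m\le d$. Moreover, $\sigma=\mathcal H^m|_V\otimes\vartheta$ has the same support as $\nu'$, and the two measures are comparable on small balls centered there. So $\nu'=g\sigma$ with $g\approx1$. A tangent of $\nu'$ at a Lebesgue point of $g$ is a product measure.
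\end{proof}

\begin{lemma}\label{transfer}
Let $\eps,\eta\in(0,1)$. Suppose that $(\mu_j)_{Q_j}\to\nu$ and $\nu'\in\Tan(\nu)$. There is $N_0$ such that, for all large $j$, some cube $P\sim_{N_0}Q_j$ has the following property. If $\nu'$ is supported in a vertical plane, then $\ex(P)\le\eps$. If $\nu'$ is supported in $\{t=0\}$, then $P\in\mathcal S_\eta$. If $\nu'$ is a product measure, then $P\in\mathcal P_\eta$.
\end{lemma}

\begin{proof}
Any weak neighborhood of $\nu'$ contains a rescaling of $\nu$. For large $j$ it therefore contains $(\mu_j)_{p,\ell(P)}$ for some $P\sim_{N_0}Q_j$ and $p\in P$, where $N_0$ depends only on that rescaling. Take the neighborhood small. The last two assertions follow from the convergence of supports and the Arzel\`a--Ascoli theorem. For the first, use the plane that carries $\nu'$ to estimate $\ex(P)^2$. The terms with $\lambda\ge\lambda_0$ are $O(1/\lambda_0)$, and those with $\lambda\le\lambda_0$ are small by weak convergence.
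\end{proof}

\begin{proof}[Proof of Proposition \ref{seeds}]
Suppose that $\mu_j,Q_j$ is a counterexample with $N=j$. We may assume that $(\mu_j)_{Q_j}\to\nu$. By Lemma \ref{conv}, $\nu$ is reflectionless. In case (a), Lemmas \ref{three} and \ref{transfer} give a contradiction. In case (b), the hypothesis $Q_j\notin\mathcal L_\eta$ yields points $(X,t)\in\supp\nu$ and $(Y,t)\notin\supp\nu$. So Lemma \ref{touch} applies with $V=\R^n$. A time slice has dimension $n<d$ and cannot carry a $d$-ADR measure. Hence some member of $\Tan(\nu)$ is supported in a vertical plane, and Lemma \ref{transfer} again gives a contradiction.
\end{proof}

We record three more consequences of compactness.

\begin{lemma}\label{degenerate}
\begin{enumerate}[\rm(a)]
\item If $k=n-1$, the TSC always holds. If $k=n-2$, it follows from the HSDC.
\item If $\eta$ is small, then $\ex(Q)\gtrsim1$ for all $Q\in\mathcal P_\eta\cup\mathcal S_\eta$.
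\item If $E$ is a Lip$(1,1/2)$ graph, then $\mathcal P_\eta\cup\mathcal S_\eta$ is empty for small $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a limit $\nu$ of rescalings to cubes $Q_j\in\mathcal S_{1/j}$. Then $\nu|_{B_2}$ is carried by $\{t=0\}$. This is impossible if $d=n+1$, so in that case $\mathcal S_\eta$ is empty for small $\eta$. If $d=n$, then $\nu|_{B_2}=g(X)\,dX\otimes\delta_{\{t=0\}}$ with $g$ bounded. A tangent at a Lebesgue point where $g>0$ is a product measure. By Lemma \ref{transfer}, for each $\eta$ there is thus $j$ such that every $Q\in\mathcal S_{1/j}$ has some $P\sim_jQ$ in $\mathcal P_\eta$. Now (a) follows from \eqref{carl}.

If instead $Q_j\in\mathcal P_{1/j}$, then $\nu$ is a product measure. In both cases, $\nu|_{B_2}$ gives no mass to any Lip$(1,1/2)$ graph over a vertical plane, because the time slices of such a graph have dimension $k$. If (b) or (c) failed, some such $\nu$ would be carried by a vertical plane or by a Lip$(1,1/2)$ graph. This contradicts $\nu(B_2)>0$.
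\end{proof}

\subsection{Flat Trees}

The following number measures how far the density of $\mu$ is from constant, as seen from a vertical plane $L$:
\[
\gamma_N(Q,L)=\ell(Q)^{-d-1}\sup_{\lambda,\psi}\Big|\int_{4\lambda B_Q}\psi\circ\pi_L\,d\mu\Big| .
\]
Here $1\le\lambda\le N$, and $\psi$ is a $1$-Lipschitz function on $L$, supported in $B(\pi_Lc_Q,\lambda\ell(Q))$, with Lebesgue integral zero.

A \emph{tree} with top $Q_0$ is a nonempty family $\T$ of subcubes of $Q_0$ that contains, with each $Q$, all $P$ such that $Q\subseteq P\subseteq Q_0$. It is \emph{$\delta$-flat} if $\ex(Q)\le\delta$ and $\angle(L_Q,L_{Q_0})\le1/10$ for all $Q\in\T$. The next lemma does not involve the Riesz transform. Its graph construction is modeled on that of \cite{DS1}.

\begin{lemma}\label{tree}
For every $N\ge1$ there is $\delta>0$ such that each $\delta$-flat tree satisfies
\begin{gather}
\sum_{Q\in\T}\gamma_N(Q,L_{Q_0})^2\mu(Q)\lesssim_N\mu(Q_0),\label{density}\\
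\mu\Big(\bigcup\{Q\in\T:\angle(L_Q,L_{Q_0})>1/20\}\Big)\lesssim\sum_{Q\in\T}\ex(Q)^2\mu(Q).\label{angle}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $\T$ is finite and $L_{Q_0}=\PP^k$. Write $\pi=\pi_{\PP^k}$. Each $L_Q$, $Q\in\T$, is the graph of an affine function $a_Q(x)$ with $\angle(L_Q,L_{Q_0})\le|\nabla a_Q|\le1/5$. We denote balls of $\PP^k$ by $B'$, and put
\[
\lambda B_Q'=B'(\pi c_Q,\lambda\ell(Q)),\qquad E_0=E\cap5NB_{Q_0},\qquad D(p)=\min_{Q\in\T}\big(\ell(Q)+\dist(p,Q)\big).
\]
The function $D$ is positive and $1$-Lipschitz.

\smallskip
\emph{Step 1: a cone condition.} We claim that
\begin{equation}\label{cone}
\|p-q\|\le2\|\pi p-\pi q\|+D(p)/10,\qquad p,q\in E_0 .
\end{equation}
Put $r=\|p-q\|+D(p)\le16N\ell(Q_0)$. Take a cube attaining $D(p)$, and let $Q$ be its largest ancestor in $\T$ with $\ell(Q)\le r$. Then $r\le16N\ell(Q)$ and $p,q\in18NB_Q$. If $\delta$ is small, Lemma \ref{excess}(b) places both points within $r/100$ of $L_Q$. So their $z$-coordinates differ by at most $\frac15\|\pi p-\pi q\|+\frac3{100}r$, and \eqref{cone} follows.

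In particular, if $Q\in\T$, $\lambda\ge1$, $q\in E_0$ and $\pi q\in\lambda B'_Q$, then $q\in3\lambda B_Q$. Hence, for fixed $\lambda$, the balls $\lambda B_Q'$ of one generation have bounded overlap.

\smallskip
\emph{Step 2: the density.} For $p\in E_0$ let $\Delta_p=B'(\pi p,D(p)/10)$, and define on $\PP^k$
\begin{equation}\label{gdef}
g=\int_{E_0}|\Delta_p|^{-1}\mathbf 1_{\Delta_p}\,d\mu(p).
\end{equation}
If $\Delta_p$ meets $\Delta_q$, then \eqref{cone} gives $\|p-q\|\le\frac58D(p)$, and so $D(q)\approx D(p)$. Thus $g\lesssim1$ and $\|g\|_2^2\lesssim_N\mu(Q_0)$.

Let $Q\in\T$, and let $\lambda,\psi$ be as in the definition of $\gamma_N(Q,\PP^k)$. If $\Delta_p$ meets $\lambda B_Q'$, then $p\in3\lambda B_Q$, by \eqref{cone} and the bound $D(p)\le\ell(Q)+\|p-c_Q\|$. Therefore
\[
\ell(Q)^{-d-1}\Big|\int_{4\lambda B_Q}\psi\circ\pi\,d\mu-\int_{\PP^k}\psi g\Big|\le b(Q):=\ell(Q)^{-d-1}\int_{4NB_Q}D\,d\mu .
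\]
If $p\in4NB_Q$ and $Q\in\T$, then $D(p)\le5N\ell(Q)$. Hence $b(Q)\lesssim_N1$, and summing a geometric series for each $p$ gives
\begin{equation}\label{bsum}
\sum_{Q\in\T}b(Q)\mu(Q)\lesssim_N\mu(Q_0).
\end{equation}
Now \eqref{density} follows from Lemma \ref{bessel} on $\PP^k$, applied to $g$ and the functions $\psi/\ell(Q)$.

\smallskip
\emph{Step 3: the graph.} Choose smooth functions $\chi_Q\ge0$, $Q\in\T$, supported in $4B'_Q$, with $|\nabla^a\partial_t^b\chi_Q|\lesssim_{a,b}\ell(Q)^{-a-2b}$, such that for each $\ell$
\[
\sum_{\ell(Q)=\ell}\chi_Q=1\quad\text{on}\quad U_\ell=\bigcup_{\ell(Q)=\ell}3B_Q'.
\]
Put $F_{\ell(Q_0)}=0$. For $\ell<\ell(Q_0)$ define
\[
F_\ell=F_{2\ell}+\sum_{\ell(Q)=\ell}u_Q,\qquad u_Q=\chi_Q\,(a_Q-F_{2\ell}),
\]
and let $F=\sum_{Q\ne Q_0}u_Q$. On $U_\ell$ we have $F_\ell=\sum_{\ell(Q)=\ell}\chi_Qa_Q$. Since $4B_Q'\subset U_{2\ell(Q)}$, it follows that $u_Q=\chi_Q\sum_{\ell(P)=2\ell(Q)}\chi_P(a_Q-a_P)$. By Step 1 and Lemma \ref{excess}(c),
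\begin{equation}\label{atoms}
|\nabla^a\partial_t^bu_Q|\lesssim_{a,b}\ex(Q)\,\ell(Q)^{1-a-2b},\qquad\text{and}\qquad|F-a_Q|\lesssim\delta\,\ell(Q)\ \text{ on }3B_Q' .
\end{equation}
The functions $\nabla u_Q$ have integral zero. So Lemma \ref{bessel} gives $\|\nabla F\|_2^2\lesssim\sum_{Q\in\T}\ex(Q)^2\mu(Q)$.

Suppose that $|\nabla a_Q|>1/20$. Integrate $\nabla(F-a_Q)$ by parts against a bump function in $B_Q'$. For small $\delta$, \eqref{atoms} gives $\int_{B'_Q}|\nabla F|^2\gtrsim\ell(Q)^d$. Among these cubes choose $Q_i$ so that the balls $B'_{Q_i}$ are disjoint and their triples cover all the $B'_Q$. By Step 1, the union in \eqref{angle} lies in $\bigcup_i9B_{Q_i}$. Its measure is therefore $\lesssim\sum_i\ell(Q_i)^d\lesssim\|\nabla F\|_2^2$.
\end{proof}

\subsection{Summing the Excess Over Flat Cubes}

Fix $\eta\in(0,1)$, and put
\[
\kappa_N(Q)^2=\omega_N(Q)^2+\sum_{P\in\mathcal S_\eta,\ P\prec_NQ}\frac{\ell(P)\mu(P)}{\ell(Q)\mu(Q)} .
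\]
The following estimate is proved in Section \ref{sec:decay}.

\begin{proposition}\label{decay}
There is $N=N(n,k,C_0,\eta)$ with the following property. Suppose that $\ex(Q)\le1/N$, and that $\gamma_N(Q,L)\le1/N$ for some vertical plane $L$ with $\angle(L,L_Q)\le1/10$. Then each child $Q'$ of $Q$ satisfies
\[
\ex(Q')\le\tfrac34\,\ex(Q)+CN\kappa_N(Q).
\]
\end{proposition}

\begin{proposition}\label{flatsum}
Suppose that $\mu$ satisfies \eqref{test} and the TSC. Then there is $\eps>0$ such that $\ex^2\mathbf 1_{\{\ex\le\eps\}}$ is Carleson.
\end{proposition}

\begin{proof}
Take $\eta$ such that $\mathcal S_\eta$ is Carleson, and take $N$ from Proposition \ref{decay}. By Lemma \ref{osc} and \eqref{carl}, $\kappa_N^2$ is Carleson. Take $\delta\le1/N$ from Lemma \ref{tree}. Decrease it so that $\angle(L_{Q'},L_Q)\le1/20$ whenever $Q'$ is a child of $Q$ and $\ex(Q)\le\delta$. We will next choose a large integer $M$, and finally $\eps$.

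Let $\ex(Q_0)\le\eps$. Call $Q\subseteq Q_0$ a \emph{stopping cube} if it is maximal among the cubes with at least one of the following properties:
\begin{enumerate}[(I)]
\item $\sum_{Q\subseteq P\subseteq Q_0}\kappa_N(P)^2>\eps^2$;
\item at least $M$ cubes $P$ with $Q\subseteq P\subseteq Q_0$ have $\gamma_N(P,L_{Q_0})>1/N$;
\item $\angle(L_Q,L_{Q_0})>1/20$.
\end{enumerate}
Let $\T(Q_0)$ be the tree of subcubes of $Q_0$ that are not strictly contained in a stopping cube. Let $G(Q_0)$ be the set of points of $Q_0$ that lie in no stopping cube.

We claim that there is $C_M$, independent of $\eps$, such that for small $\eps$ every chain $Q_0\supset Q_1\supset\dots\supset Q_m$ of consecutive cubes of $\T(Q_0)$ satisfies
\begin{equation}\label{chain}
\sum_{i\le m}\ex(Q_i)^2\le C_M\eps^2\le\delta^2 .
\end{equation}
We argue by induction on $m$. None of $Q_0,\dots,Q_{m-1}$ is a stopping cube, and each has excess at most $\delta$. So Proposition \ref{decay} applies to all but fewer than $M$ of them. For the exceptions we use $\ex(Q_{i+1})\lesssim\ex(Q_i)$. Iterating, we get for $i\le m$
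\[
\ex(Q_i)\le C^{M}\Big((3/4)^i\eps+N\sum_{l<i}(3/4)^{i-l}\kappa_N(Q_l)\Big).
\]
Since $\sum_{l<m}\kappa_N(Q_l)^2\le\eps^2$, Young's inequality gives \eqref{chain}.

Thus $\T(Q_0)$ is $\delta$-flat, and $\sum_{Q\in\T(Q_0)}\ex(Q)^2\mu(Q)\le C_M\eps^2\mu(Q_0)$. By \eqref{density}, the stopping cubes of type (II) have total measure $\lesssim_NM^{-1}\mu(Q_0)$. By \eqref{angle}, those of type (III) have total measure $\lesssim C_M\eps^2\mu(Q_0)$. Choose $M$, and then $\eps$, so that each total is at most $\mu(Q_0)/4$. Estimating the cubes of type (I) from their definition, we obtain
\begin{equation}\label{top}
\mu(Q_0)\le2\mu(G(Q_0))+2\eps^{-2}\sum_{P\in\T(Q_0)}\kappa_N(P)^2\mu(P).
\end{equation}

Now fix $S\in\DD$. Start a tree at each maximal subcube of $S$ with $\ex\le\eps$. Strictly inside each stopping cube, start new trees at the maximal cubes with $\ex\le\eps$, and continue in this way. The trees are disjoint, the sets $G(Q_0)$ are disjoint, and every $Q\subseteq S$ with $\ex(Q)\le\eps$ belongs to one of the trees. Summing \eqref{top} shows that the measures of the tops add up to $O(\mu(S))$. With \eqref{chain}, this proves the proposition.
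\end{proof}

\subsection{The Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{main2}]
For (a), take $\eta$ such that $\mathcal P_\eta\cup\mathcal S_\eta$ is Carleson. Take $\eps$ from Proposition \ref{flatsum}, and then $N$ from Proposition \ref{seeds}. By Lemma \ref{excess}(a),
\[
\ex(Q)^2\lesssim_N\omega_N(Q)^2+\sum_{P\sim_NQ}\ex(P)^2\mathbf 1_{\{\ex(P)\le\eps\}}+\sum_{P\sim_NQ}\mathbf 1_{\mathcal P_\eta\cup\mathcal S_\eta}(P).
\]
All three terms are Carleson, by Lemma \ref{osc}, Proposition \ref{flatsum} and \eqref{carl}. For (b), the TSC holds by Lemma \ref{degenerate}(a). By Proposition \ref{seeds}(b), the same inequality holds without the last term when $Q\notin\mathcal L_\eta$.
\end{proof}

Theorem \ref{nohsdc} follows, since $\beta(Q)\lesssim\ex(Q)$.

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)} and {\rm(b)}]
Part (b) is Lemma \ref{degenerate}(a). The ``if'' direction of (a) follows from Theorem \ref{main2}(a) and Lemma \ref{excess}(d). Conversely, suppose that $\ex^2$ is Carleson. Lemma \ref{degenerate}(b) gives the HSDC and the TSC, and $\mathcal R^+$ is bounded by Proposition \ref{converse}.
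\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
ADR measures with the same support are comparable. So we may assume that $\mu$ is the image of $dx\,dt$ under the graph map. We show that the transversal components of $K$ control the others.

Put $W=|t|\Phi$ and $\Psi=\sum_{\eps<r\le R}\zeta\circ\delta_{1/r}$. Then $\nabla(W\Psi)=-\frac12K\Psi+W\nabla\Psi$. The last term is $O(\|\cdot\|^{-d})$ and is supported where $\|\cdot\|\approx\eps$ or $\|\cdot\|\approx R$, so $|W\nabla\Psi|*\mu\lesssim1$. For $1\le i\le k$ and every $s$,
\[
\int_{\R^k}\partial_{y_i}\big[(W\Psi)(x-y,A(x,t)-A(y,s),t-s)\big]\,dy=0 .
\]
Apply the chain rule and integrate in $s$. Writing $K=(K^1,\dots,K^n)$, we get on $E$
\[
(K^i\Psi)*\mu=-\sum_{m=1}^{n-k}(K^{k+m}\Psi)*\big((\partial_iA_m)\,\mu\big)+O(1+\|A\|_\lip).
\]
Since $\nabla A\in L^\infty$, the hypothesis gives \eqref{test} for all $n$ components. The HSDC and the TSC hold by Lemma \ref{degenerate}(c). So $\mu$ is parabolic uniformly rectifiable by Theorem \ref{main2}(a), and $A$ is regular by (K2).
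\end{proof}

\section{Decay of the Excess}\label{sec:decay}

In this section $\eta$ is fixed, and constants may depend on it.

\subsection{A Poincar\'e Inequality}

The energy defined by $\Phi$ ignores pairs of points with equal times. It still controls the seminorm $[\,\cdot\,]$, up to an error from the cubes of $\mathcal S_\eta$.

\begin{lemma}\label{poincare}
Let $c_Q=0$ and $\ell(Q)=1$. If $f$ is Lipschitz and supported in $B_\rho$, and $N\ge\rho+2$, then
\[
[f]^2\lesssim\sum_{r\le64}\Lambda_r(f,f)+\|f\|_{L^2(\mu)}^2+\|f\|_\lip^2\,\kappa_N(Q)^2 .
\]
\end{lemma}

\begin{proof}
Pairs with $\|p-q\|\ge1$ contribute $O(\|f\|_2^2)$ to $[f]^2$. The other pairs contribute at most a constant times
\[
\sum_{P\prec_NQ}I(P),\qquad I(P)=\ell(P)^{-1}\inf_c\int_{2B_P}|f-c|^2\,d\mu .
\]
For $P\in\mathcal S_\eta$ we use $I(P)\lesssim\|f\|_\lip^2\,\ell(P)\mu(P)$.

Let $P\notin\mathcal S_\eta$ and $\ell=\ell(P)$. Take two points of $E\cap2B_P$ whose times differ by more than $\eta\ell^2$. Let $D_1,D_2$ be the balls of radius $\eta^{1/2}\ell/4$ about them. Let $\Omega_P$ be the set of pairs of points of $3B_P$ whose times differ by at least $\eta\ell^2/4$. Then $D_1\times D_2\subset\Omega_P$, and each $p\in2B_P$ satisfies $\{p\}\times D_i\subset\Omega_P$ for some $i$. On $\Omega_P$ we have $\Phi(p-q)\gtrsim\ell^{-d-1}$. Comparing $f$ with its means on $D_1$ and $D_2$ gives
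\[
I(P)\lesssim\iint_{\Omega_P}|f(p)-f(q)|^2\,\Phi(p-q)\,d\mu(p)\,d\mu(q).
\]
On $\Omega_P$ we also have $\ell\lesssim\|p-q\|\le6\ell\le6$. So the sets $\Omega_P$ have bounded overlap, and $\Phi(p-q)=\sum_{r\le64}\Phi_r(p-q)$ on them.
\end{proof}

\subsection{A Liouville Theorem}

\begin{lemma}\label{liouville}
Let $\nu$ be Lebesgue measure on $\PP^k$. Suppose that $\int_{B_r}|h|^2d\nu\lesssim r^{d+3}$ for $r\ge1$, and that $\Lambda^\nu(h,\varphi)=0$ for every $\varphi\in C_c^\infty(\PP^k)$ with integral zero. Then $h$ is an affine function of $x$ alone.
\end{lemma}

\begin{proof}
We have $\Lambda_r(h,\varphi)=\int h\,\mathcal N_r\varphi\,d\nu$, where
\[
\mathcal N_r\varphi(q)=\int_{\PP^k}(\varphi(q)-\varphi(p))\,\Phi_r(p-q)\,dp .
\]
Let $\varphi$ be a Schwartz function with integral zero. For $r\le1$, Taylor's formula and the evenness of $\Phi_r$ give $|\mathcal N_r\varphi(q)|\lesssim r(1+\|q\|)^{-d-2}$. For $r>1$, the cancellation of $\varphi$ gives
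\[
|\mathcal N_r\varphi(q)|\lesssim r^{-1}|\varphi(q)|+r^{-d-2}(1+\|q\|/r)^{-d-3}.
\]
So $\sum_r|\mathcal N_r\varphi(q)|\lesssim(1+\|q\|)^{-d-2}$, with a constant bounded by a Schwartz seminorm of $\varphi$. The function $h$ is integrable against this weight. By density, $\int h\,\mathcal N\varphi\,d\nu=0$ for all such $\varphi$, where $\mathcal N=\sum_r\mathcal N_r$.

The symbol of $\mathcal N$ is
\[
\int_{\PP^k}(1-\cos(x\cdot\xi+t\tau))\,\Phi\,dx\,dt=c\int_0^\infty\frac{1-e^{-t|\xi|^2}\cos t\tau}{t^{3/2}}\,dt=c'\operatorname{Re}\sqrt{|\xi|^2+i\tau}.
\]
It is smooth and positive away from the origin. Hence every function whose Fourier transform is smooth and compactly supported away from the origin has the form $\mathcal N\varphi$. So $\widehat h$ is supported at the origin, and $h$ is a polynomial. The growth bound excludes all terms of parabolic degree two or more, including $t$.
\end{proof}

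\subsection{The Proof of Proposition \ref{decay}}

We always have $\ex(Q')\lesssim\ex(Q)$. So it suffices to prove $\ex(Q')\le\frac34\ex(Q)$ under the extra assumptions $\ex(Q)>0$ and $\kappa_N(Q)\le\ex(Q)/N$. Suppose that this fails for every $N=j$, with data $\mu_j,Q_j,Q_j',L_j$. Rescale and rotate so that $c_{Q_j}=0$, $\ell(Q_j)=1$ and $L_{Q_j}=\{z=z_j\}$. Put $\ex_j=\ex(Q_j)$ and $h_j=(z-z_j)/\ex_j$. Then $\ex_j\to0$, $z_j\to0$, and
\begin{equation}\label{growth}
\int_{B_r}|h_j|^2\,d\mu_j\le r^{d+3},\qquad r\ge1 .
\end{equation}
Along a subsequence, $\mu_j\to\nu$ and $h_j\mu_j\to h\nu$. Here $\nu\ne0$ is supported in $\PP^k$, and $h$ satisfies \eqref{growth} with respect to $\nu$.

\smallskip
\emph{Step 1: the limit measure.} Translating $L_j$ does not change $\gamma_j(Q_j,L_j)$. So we may assume that $0\in L_j$ and $L_j\to L$, with $\angle(L,\PP^k)\le1/10$. The map $\pi_L:\PP^k\to L$ is a linear isomorphism with $\|\pi_Lq\|\ge\|q\|/2$. Let $\psi$ be a $1$-Lipschitz function on $L$, supported in some $B_\lambda$ with $\lambda\geq1$, with integral zero. Transfer it to $L_j$ by rotations that tend to the identity. The function $\psi\circ\pi_L$ vanishes on $\PP^k\setminus B_{2\lambda}$, so the bound $\gamma_j(Q_j,L_j)\le1/j$ gives $\int\psi\circ\pi_L\,d\nu=0$. Hence $\nu$ is a positive multiple of Lebesgue measure on $\PP^k$.

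\smallskip
\emph{Step 2: a Caccioppoli inequality.} Fix $\rho\ge32$, and let $j\ge2\rho+2$. We claim that
\begin{equation}\label{cacc}
[h_j]_{B_\rho}\lesssim_\rho1 .
\end{equation}
In this step all norms refer to $\mu_j$, and constants may depend on $\rho$. Let $0\le\chi\le1$ be $1$-Lipschitz, equal to $1$ on $B_\rho$, and supported in $B_{2\rho}$. Let $u$ be a component of $h_j$ minus its mean with respect to $\chi^2\mu_j$. Then $\int_{B_r}u^2\,d\mu_j\lesssim r^{d+3}$ for $r\ge1$, and $\|\chi u\|_\lip\lesssim1/\ex_j$. The function $\varphi=\chi^2u$ has integral zero, and $[\varphi]\lesssim[\chi u]+1$. Since $\omega_j(Q_j)\le\ex_j$,
\[
|\Lambda(u,\varphi)|\le\ex_j^{-1}|\Lambda(X,\varphi)|\lesssim1+[\chi u].
\]
By \eqref{large}, the terms with $r>2\rho$ add up to $O(1)$. For $r\le2\rho$ we use the identity
\[
\Lambda_r(u,\chi^2u)=\Lambda_r(\chi u,\chi u)-\frac12\iint u(p)u(q)\,(\chi(p)-\chi(q))^2\,\Phi_r(p-q)\,d\mu_j(p)\,d\mu_j(q),
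\]
in which the last term is $O(r)$. Therefore $\sum_{r\le2\rho}\Lambda_r(\chi u,\chi u)\lesssim1+[\chi u]$, and each summand is nonnegative. Since $\kappa_j(Q_j)\le\ex_j$, Lemma \ref{poincare} gives $[\chi u]^2\lesssim1+[\chi u]$. The number $[\chi u]$ is finite, so \eqref{cacc} follows.

\smallskip
\emph{Step 3: the limit height.} Let $\varphi\in C_c^\infty(\PP^n)$ satisfy $\int\varphi\,d\nu=0$, and let $\varphi_j$ be as in Lemma \ref{conv}. Then
\[
|\Lambda^{\mu_j}(h_j,\varphi_j)|\lesssim_\varphi\omega_j(Q_j)/\ex_j\le1/j .
\]
By \eqref{growth}, \eqref{cacc} and Lemma \ref{conv}, $\Lambda^\nu(h,\varphi)=0$. Lemma \ref{liouville} shows that $h=a(x)$ for an affine map $a$.

Put $w_j=h_j-a(x)$. Then $w_j\mu_j\to0$ weakly, and $[w_j]_{B_\rho}$ is bounded for each $\rho$. For $0<s<1$ let $\phi_s=(1-\|\cdot\|/s)_+$ and $\bar w_j=\phi_s*(w_j\mu_j)/(\phi_s*\mu_j)$. On $\supp\mu_j$ the denominator is $\gtrsim s^d$, and the numerator tends to zero locally uniformly. Also, by Jensen's inequality, $\int_{B_\rho}|w_j-\bar w_j|^2d\mu_j\lesssim s\,[w_j]^2_{B_{\rho+1}}$. Letting $j\to\infty$ and then $s\to0$, we get
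\begin{equation}\label{strong}
\int_{B_\rho}|w_j|^2\,d\mu_j\to0\qquad\text{for every }\rho .
\end{equation}

\emph{Step 4: conclusion.} The distance to the vertical plane $\{z=z_j+\ex_ja(x)\}$ is at most $\ex_j|w_j|$. Since $\ell(Q_j')=1/2$ and $\|c_{Q'_j}\|<1$,
\[
\frac{\ex(Q_j')^2}{\ex_j^2}\le\sup_{\lambda\ge1}\ 2^{d+2}\lambda^{-d-3}\int_{B_{1+\lambda/2}}|w_j|^2\,d\mu_j .
\]
By \eqref{growth}, the norm of $w_j$ in $L^2(B_r,\mu_j)$ is at most $r^{(d+3)/2}(1+Cr^{-1/2})$. So, as $\lambda\to\infty$, the expression in the supremum is at most $\frac12+o(1)$, uniformly in $j$. Choose $\lambda_0$ so that it is at most $0.55$ for $\lambda\ge\lambda_0$. For $\lambda\le\lambda_0$ it tends to zero uniformly, by \eqref{strong}. Since $0.55<9/16$, we get $\ex(Q_j')<\frac34\ex_j$ for large $j$. This contradiction proves the proposition.\qed

\section{Two Counterexamples}\label{sec:examples}

\subsection{The Proof of Theorem \ref{main}(c)}

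Here $d<n$. Let $Z\subset[0,1]^n$ be the Cantor set obtained by keeping the $2^n$ corner cubes of ratio $2^{-n/d}<1/2$ at each stage. Let $\mu$ be its natural measure, placed in $\{t=0\}$. Then $\mu$ is $d$-ADR, and $\mathcal R^+=0$ on $L^2(\mu)$ because $K^+(X,0)=0$. The set $Z$ is uniformly disconnected, so no limit of rescalings of $\mu$ has a segment in its support. Hence $\mathcal P_\eta$ is empty for small $\eta$, and the HSDC holds. But every cube belongs to every $\mathcal S_\eta$. By Lemmas \ref{degenerate}(b) and \ref{excess}(d), $\mu$ is not parabolic uniformly rectifiable.\qed

\subsection{A Density That the Riesz Transform Barely Sees}

The rest of this section proves Theorem \ref{counter}. Until the last paragraph we take $n=1$ and $d=2$, and write points as $(x,t)$. Let $\mathcal C\subset[0,1]$ be the Cantor set of ratio $1/4$, and let $\vartheta$ be its natural probability measure.

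We will perturb $dx\otimes\vartheta$ by $\sin x\,dx\otimes f\vartheta$, restore the original structure at a much smaller scale, and repeat. Since $\int K(x-y,t)\sin y\,dy=-4\sqrt\pi\,e^{-|t|}\cos x$ for $t\neq0$,
\begin{equation}\label{mode}
\sum_rK_r^\pm*(\sin x\,dx\otimes f\vartheta)=-4\sqrt\pi\,u^\pm(t)\cos x,\qquad u^\pm(t)=\int_{\pm(t-s)>0}e^{-|t-s|}f(s)\,d\vartheta(s).
\end{equation}

\begin{lemma}\label{profile}
For every $\theta>0$ there is $f$ with $|f|\le1/10$ such that $u^\pm$ vanish outside $[0,1]$ and
\[
\|u^+\|^2_{L^2(\vartheta)}+\|u^-\|^2_{L^2(\vartheta)}<\theta\Big(\int f\,d\vartheta\Big)^2 .
\]
\end{lemma}

\begin{proof}
The functions $u^\pm$ vanish outside $[0,1]$ exactly when $f$ is orthogonal to $e^{s}$ and $e^{-s}$ in $L^2(\vartheta)$. Bounded functions are dense in this subspace. So, if the lemma fails, $|\int f\,d\vartheta|$ is bounded on the subspace by a multiple of the norm of $(u^+,u^-)$. By the Hahn--Banach theorem there are $v^\pm\in L^2(\vartheta)$ with $\int f\,d\vartheta=\int(u^+v^++u^-v^-)\,d\vartheta$ for all such $f$. By Fubini's theorem,
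\[
\phi(s):=e^sA(s)+e^{-s}B(s)=1\qquad\text{for }s\in\mathcal C,
\]
where $A,B$ are continuous functions of bounded variation on $[0,1]$ with $dA,dB\ll\vartheta$.

On a gap $(c-l,c+l)$ of $\mathcal C$, the functions $A$ and $B$ are constant, so $\phi(s)=\cosh(s-c)/\cosh l$. Thus $\phi$ is Lipschitz in the Euclidean sense. The singular part $e^sdA+e^{-s}dB$ of $d\phi$ must therefore vanish. So $\phi'=e^sA-e^{-s}B$, and $\phi\in C^1$. Since $\phi$ is constant on the perfect set $\mathcal C$, we get $\phi'=0$ on $\mathcal C$. This contradicts $\phi'(c+l)=\tanh l\ne0$.
\end{proof}

For $j=1,2,\dots$, take the function $f$ for $\theta=2^{-j}$ and repeat it $\lceil(\int f\,d\vartheta)^{-2}\rceil$ times. This gives a sequence $(f_l)_{l\ge0}$, with corresponding $u_l^\pm$ and $m_l=\int f_l\,d\vartheta$, such that
\begin{equation}\label{series}
\sum_lm_l^2=\infty,\qquad\sum_l\|u_l^\pm\|^2_{L^2(\vartheta)}<\infty .
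\end{equation}
The functions $u_l^\pm$ are uniformly bounded and uniformly H\"older of order $1/2$.

\subsection{Construction of the Measure}

Let $L_0=1$, let $L_1$ be a very small dyadic number, and put $L_{l+1}=L_l^{100}$ for $l\ge1$. Put $\rho_l=L_l^{3/2}$. We call $(\rho_{l+1},\rho_l]$ the \emph{$l$-th range} of scales.

A \emph{block} of generation $l$ is a triple $b=(I,a,w)$, where $I$ is a dyadic interval of length $L_l$, $a\in\R$, and $w>0$ is the \emph{width}. Let $\vartheta_b$ be the image of $w\vartheta$ under $s\mapsto a+w^2s$, and let $f_b(t)=f_l((t-a)/w^2)$. Let $I'$ be the union of the periods $[2\pi wj,2\pi w(j+1)]$ contained in $I$. Put
\[
\mu_b=\mathbf 1_I\,dx\otimes\vartheta_b,\qquad\sigma_b=\mathbf 1_{I'}\sin(x/w)\,dx\otimes f_b\vartheta_b .
\]
Generation $0$ consists of the single block $([0,1),0,1)$. A block $b=(I,a,w)$ of generation $l$ has one child for each dyadic interval $J\subset I$ of length $L_{l+1}$ and each construction interval $P$ of $\mathcal C$ of length $L_{l+1}^4$. This child is $(J,\,a+w^2\min P,\,w')$, where $w'$ is chosen to preserve mass:
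\[
L_{l+1}w'=(\mu_b+\sigma_b)\big(J\times(a+w^2P)\big).
\]
Let $\mu_l$ and $\sigma_l$ be the sums of $\mu_b$ and $\sigma_b$ over generation $l$.

We have $0.9\le w'/(wL_{l+1}^2)\le1.1$, and the left endpoints of the intervals $P$ are at least $3L_{l+1}^4$ apart. Induction gives the following facts about a block $b=(I,a,w)$ of generation $l\ge1$.
\begin{itemize}
\item $L_l^{2.1}\le w\le2L_l^2$, and the descendants of $b$ lie in $I\times[a,a+1.01w^2]$.
\item The time interval of any other block of generation $l$ over $I$ is at distance at least $1.4w^2$ from $[a,a+w^2]$. The distance is at least $L_l$ unless the two blocks are siblings, and siblings have comparable widths.
\end{itemize}

We pass from $\mu_l$ to $\mu_{l+1}$ in three moves. Adding $\sigma_l$ moves mass horizontally by at most $2\pi w$. Averaging the density in $x$ over each $J$ moves mass by at most $L_{l+1}$, and changes the density by $O(L_{l+1}/w)=O(L_{l+1}^{1/2})$. Passing to the children then moves mass in time by a parabolic distance $O(L_{l+1}^2)$. So $\mu_l$ converges weakly to a probability measure $\mu$, and:
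\begin{equation}\label{move}
\begin{minipage}{0.85\textwidth}
$\mu$ is obtained from a measure $\mu_l+\sigma_l+O(L_{l+1}^{1/2})\,\mu_l$, which is comparable to $\mu_l$, by moving the mass of each block a distance $O(L_{l+1}^2)$.
\end{minipage}
\end{equation}
Let the \emph{cell} $E_b$ be the support of the limit of the descendants of $b$. The strip over a dyadic interval of length $L_l$ has $\mu_l$-measure at most $1.1^lL_l$, so vertical lines are $\mu$-null. Hence the cells of one generation partition $\supp\mu$ up to a null set.

Over each dyadic interval of length $L_l$, the measure $\mu_l$ is the product of $dx$ with a measure in time. This time factor gives mass $\approx r$ to an interval of length $r^2$ centered on its support, whenever $r\lesssim\rho_l$. For $r\le w$ this is the regularity of $\vartheta$. For larger $r$ the interval meets only siblings, whose masses are comparable to those of the pieces of the parent that they replace. With \eqref{move}, this shows that $\mu$ is $2$-ADR. It also gives two strip estimates. Let $\Sigma_{l,r}=\{(x,t):\dist(x,L_l\mathbb Z)<4r\}$, with $r$ in the $l$-th range. Then
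\begin{equation}\label{strip}
\mu(\Sigma_{l,r}\cap E_b)\lesssim\frac r{L_l}\,\mu(E_b),\qquad\mu(\Sigma_{l,r}\cap B(p,R))\lesssim rR\quad\text{for }r\le R\le\rho_l,
\end{equation}
where $b$ is any block of generation $l$.

\subsection{The Riesz Transform Is Bounded}

Let $\phi$ be smooth, odd in $x$ and supported in $B_{3r}$, with $\|\phi\|_\lip\lesssim r^{-3}$. Let $r$ be in the $l$-th range, let $b=(I,a,w)$ have generation $l$, and let $p\in E_b\setminus\Sigma_{l,r}$. Then $\phi*\mu_l(p)=0$ by oddness, and
\begin{equation}\label{piece}
\phi*\mu(p)=\phi*\sigma_l(p)+O(L_{l+1}^{1/2}),\qquad|\phi*\sigma_l(p)|\lesssim\min\{r/w,\,w/r\}.
\end{equation}
The first statement follows from \eqref{move}. For the second, note that only siblings of $b$ contribute. When $r\le w$, use oddness and the Lipschitz bound for $\mathbf 1_{I'}\sin(x/w)$. When $r\geq w$, integrate by parts in $x$. On $\Sigma_{l,r}$ we use the trivial bound $|\phi*\mu|\lesssim1$.

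We verify \eqref{T1} for $H=K^\pm$. The $l$-th range contains $O(\log(1/L_{l+1}))$ dyadic scales. Cover $B(p,R)$ by balls of radius $\min\{R,\rho_l\}$. Then \eqref{strip} and \eqref{piece} give, for each $l$,
\begin{equation}\label{onerange}
\int_{B(p,R)}\ \sum_{\rho_{l+1}<r\le\min\{R,\rho_l\}}|K^\pm_r*\mu|\,d\mu\lesssim R^2 .
\end{equation}

For a complete range we need more precision. Let $l\ge1$ and $G_l=\sum_{\rho_{l+1}<r\le\rho_l}K_r^\pm*\mu$. On each cell $E_b$ of generation $l$, put
\[
U_l(x,t)=-4\sqrt\pi\,u_l^\pm\big((t-a)/w^2\big)\cos(x/w).
\]
Let $p\in E_b\setminus\Sigma_{l,\rho_l}$. In $B(p,\rho_l)$, the measure $\sigma_l$ agrees with $\sigma^*=\sum_{b'}\sin(x/w')\,dx\otimes f_{b'}\vartheta_{b'}$, where $b'$ runs over $b$ and its siblings over $I$. As in \eqref{piece}, $|K^\pm_r*\sigma^*|\lesssim\min\{r/w,w/r\}$, now for all $r$. So $G_l(p)=\sum_rK_r^\pm*\sigma^*(p)+O(L_l^{1/2})$. By \eqref{mode} and scaling, the last sum equals $U_l(p)$: the other blocks contribute nothing, since $u_l^\pm$ vanishes outside $[0,1]$. On $\Sigma_{l,\rho_l}$ we use \eqref{strip} and \eqref{piece}. Altogether,
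\begin{equation}\label{GU}
\int_{E_b}|G_l-U_l|\,d\mu\lesssim L_l^{1/2}\mu(E_b).
\end{equation}

Let $\mathbb E_l$ denote averaging over the cells of generation $l$. The formula for $U_l$ defines a bounded function with Lipschitz constant $O(1/w)$, so $|U_l-\mathbb E_{l+1}U_l|\lesssim L_l$. The functions $\cos$ and $\cos\cdot\sin$ have mean zero over a period. With \eqref{move}, this gives
\[
|\mathbb E_lU_l|\lesssim L_l,\qquad\mathbb E_l(U_l^2)\lesssim\|u_l^\pm\|_{L^2(\vartheta)}^2+L_l .
\]
Thus $U_l$ differs by $O(L_l)$ from the martingale difference $\mathbb E_{l+1}U_l-\mathbb E_lU_l$. By orthogonality, \eqref{series} and \eqref{GU}, every cell $E_b$ of generation $l_1\ge1$ satisfies
\begin{equation}\label{manyranges}
\int_{E_b}\Big|\sum_{l_1\le l\le l_2}G_l\Big|\,d\mu\lesssim\mu(E_b),\qquad l_2\ge l_1 .
\end{equation}

Given $B(p,R)$ and $\eps$, let $l_1\ge1$ be the first index with $L_{l_1}\le R$. The cells of generation $l_1$ that meet the ball have total measure $O(R^2)$. The scales in $(\eps,R]$ consist of complete ranges with $l_1\le l\le l_2$, parts of at most three other ranges, and boundedly many scales above $1$. So \eqref{onerange} and \eqref{manyranges} give \eqref{T1} for both $K^+$ and $K^-$. By (K1), $\mathcal R^+$ is bounded on $L^2(\mu)$.

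\subsection{An Unbounded Operator}

Let $\psi_1\not\equiv0$ be smooth, odd, supported in $[-1,1]$, and nonnegative on $[0,1]$. Let $\psi_2$ be smooth, equal to $1$ on $[-1.1,1.1]$, and supported in $[-1.2,1.2]$. For $i\ge0$ put $r_i=1.01^{-i}$ and
\[
\phi_i(x,t)=r_i^{-2}\,\psi_1(x/r_i)\,\psi_2(t/r_i^2).
\]
Given a block $b=(I,a,w)$ of generation $l\ge1$, choose $i$ with $w\le r_i\le1.01w$. Then $r_i$ lies in the $l$-th range. Let $(x,t)\in E_b\setminus\Sigma_{l,\rho_l}$. The factor $\psi_2((t-\cdot)/r_i^2)$ equals $1$ on the time interval of $b$, and vanishes on those of the other blocks over $I$. By \eqref{piece},
\[
\phi_i*\mu(x,t)=-m_l\cos(x/w)\,\frac w{r_i}\int\psi_1(v)\sin(r_iv/w)\,dv+O(L_{l+1}^{1/2}).
\]
The integral is $\approx1$. By \eqref{move} and \eqref{strip}, $\int_{E_b}|\phi_i*\mu|^2d\mu\ge(cm_l^2-CL_l^{1/2})\,\mu(E_b)$. Summing over $b$ and $l$ and using \eqref{series}, we get $\sum_i\|\phi_i*\mu\|^2_{L^2(\mu)}=\infty$.

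Choose signs $s_i$ successively so that $s_i\phi_i*\mu$ has nonnegative inner product with $\sum_{j<i}s_j\phi_j*\mu$. Then these partial sums are unbounded in $L^2(\mu)$. The kernel $H=\sum_is_i\phi_i$ is admissible. Its truncation at $3r_i$, applied to $1\in L^2(\mu)$, differs from $\sum_{j\le i}s_j\phi_j*\mu$ by $O(1)$. So its operator is unbounded. This proves Theorem \ref{counter} for $n=1$.

For $n\ge2$, write $X=(x,x')$, and let $\mu'$ be the product of $\mu$ with Lebesgue measure on $\{x'\in[0,1]^{n-1}\}$. Let $\widetilde K_r^\pm$ be the integral in $x'$ of the first component of $K_r^\pm$. If $x'$ is at distance more than $r$ from the boundary of the cube, then $K_r^\pm*\mu'=(\widetilde K_r^\pm*\mu,0,\dots,0)$. The remaining pairs of points and scales contribute $O(R^{n+1})$ to \eqref{T1}. The functions $\widetilde K_r^\pm$ satisfy the hypotheses on $\phi$ in \eqref{piece}, and their sum is a constant multiple of the kernel $K^\pm$ for $n=1$. So the proof above shows that $\mathcal R^+$ is bounded on $L^2(\mu')$. For the unbounded operator, multiply $\phi_i$ by an even bump function in $x'$ of scale $r_i$ and integral one.\qed

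\appendix
\section{Singular Integrals on Parabolic Uniformly Rectifiable Measures}\label{app}

In codimension one, the following result comes from \cite{BHHLN1,BHHLN2}; see also the discussion in \cite[Section 1]{HJ}. The usual corona argument reduces the general case to (K3).

\begin{proposition}\label{converse}
Let $0\le k\le n-1$. If $\mu$ is a parabolic uniformly rectifiable $(k+2)$-ADR measure, then every admissible kernel $H$ defines a bounded operator on $L^2(\mu)$.
\end{proposition}

\begin{proof}
By Lemma \ref{excess}(d), $\ex^2$ is Carleson. Take $\delta$ from Lemma \ref{tree} with $N=2$, and fix $S\in\DD$. Repeat the construction in the proof of Proposition \ref{flatsum}, with $\ex$ in place of $\kappa_N$ in (I) and with (II) omitted. Along each chain of a tree we have $\sum\ex^2\lesssim\eps^2$. So, for small $\eps$, the trees are $\delta$-flat and \eqref{top} holds with $\ex$ in place of $\kappa_N$. The measures of the tops therefore add up to $O(\mu(S))$. So do the measures of the cubes outside all trees, since these have $\ex>\eps$. As $|H_r*\mu|\lesssim1$, estimate \eqref{T1} will follow once we show that
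\begin{equation}\label{treesio}
\int\Big|\sum_{Q\in\T}\mathbf 1_Q\,(H_{\ell(Q)}*\mu)\Big|\,d\mu\lesssim\mu(Q_0)
\end{equation}
for every finite tree $\T\subset\T(Q_0)$ with top $Q_0$. The same argument applies to $H(-\,\cdot)$. We use the notation from the proof of Lemma \ref{tree}.

\smallskip
\emph{The function $F$ is regular.} Given $y\in\PP^k$, take a smallest $Q\ne Q_0$ in $\T$ with $y\in\supp\chi_Q$. If there is none, $F=0$ near $y$. Otherwise $F=F_{\ell(Q)}$ near $y$ and $y\in U_{2\ell(Q)}$, so $|\nabla F(y)|\le1/5+O(\delta)$. By \eqref{atoms},
\[
|F(x,t)-F(x,s)|\lesssim\sum_\ell\min\{\ell,|t-s|/\ell\}\lesssim|t-s|^{1/2}.
\]
So $F$ is Lip$(1,1/2)$. Put $v_\ell=\sum_{Q\in\T,\,\ell(Q)=\ell}\ex(Q)\mathbf 1_{6B_Q'}$. Given $y$, let $Q_*$ be a smallest cube of $\T$ with $y\in6B'_{Q_*}$, if there is one. By \eqref{cone} and Lemma \ref{excess}(a), $v_\ell(y)$ is at most a constant times the excess of the ancestor of $Q_*$ of side $\ell$. Hence $\sum_\ell v_\ell^2\lesssim1$. Apply Taylor's formula to the $u_Q$ with $\ell(Q)\ge r$, and the size bound in \eqref{atoms} to the others. This gives
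\[
\inf_a\Big(\fint_{B'(y,r)}\frac{|F-a|^2}{r^2}\Big)^{1/2}\lesssim\sum_\ell\min\Big\{\frac r\ell,\frac\ell r\Big\}\Big(\fint_{B'(y,r)}v_\ell^2\Big)^{1/2},
\]
where $a$ ranges over affine functions of $x$. Squaring and integrating against $dy\,dr/r$ shows that the graph of $F$ is parabolic uniformly rectifiable. By (K2), $F$ is regular, with uniform constants.

\smallskip
\emph{Comparison with the graph.} Let $\Gamma(x,t)=(x,F(x,t),t)$, and let $\nu$ be the image of $g\,dy$ under $\Gamma$, with $g$ as in \eqref{gdef}. Applying \eqref{atoms} and Lemma \ref{excess}(b) to a cube attaining $D(p)$ gives $\|p-\Gamma(y)\|\lesssim D(p)$ for $p\in E_0$ and $y\in\Delta_p$.

Let $p\in Q\in\T$, $r=\ell(Q)$ and $y\in\Delta_p$, so that $D(p)\le r$. If $q\in E_0$ and $\Delta_q$ meets $B'(y,r)$, then $\|p-q\|\le4r$ by \eqref{cone}. Since $\|H_r\|_\lip\lesssim r^{-d-1}$,
\[
|H_r*\mu(p)-H_r*\nu(\Gamma(y))|\lesssim D(p)/r+b(Q).
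\]
The cubes of $\T$ that contain $p$ have consecutive side lengths. Sum over them, average over $y\in\Delta_p$, and integrate in $p$. By \eqref{bsum}, the left side of \eqref{treesio} is at most
\[
C\mu(Q_0)+\int_{\PP^k}g(y)\,\sup_{r_1\le r_2}\Big|\sum_{r_1\le r\le r_2}H_r*\nu(\Gamma(y))\Big|\,dy .
\]
By (K3) and Cotlar's inequality, the last integral is $\lesssim\|g\|_2^2\lesssim\mu(Q_0)$.
\end{proof}

\end{document}
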